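\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ex*}{Example}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\St}{\widetilde{S}}

\begin{document}

\title{On the Saito module and the generic Tjurina spectrum of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Tjurina spectrum of the generic member of an arbitrary topological class of reduced plane curve germs. Its counting function is the maximum of an explicit quadratic expression on the resolution graph, and this maximum is a lower bound for every curve of the class. The proof identifies the Tjurina spectrum with the jumps of a filtration on the Saito module and establishes a vanishing theorem for that filtration.
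\end{abstract}

\maketitle

\begin{center}Mathematics Subject Classification: Primary 14H20; Secondary 32S25, 32S35, 32S65.\end{center}

\begin{center}Keywords: Plane curves, Tjurina spectrum, Saito module.\end{center}

\section{Introduction.}

Let $S:\{f=0\}$ be a singular reduced germ of plane curve, and let $J$ be the Jacobian ideal of $f$ in $\OO=\C\{x,y\}$. The Milnor algebra $\OO/J$ carries the $V$-filtration. Its $\mu$ jumps form the Steenbrink spectrum, which depends only on the topological class of $S$. The induced filtration on the Tjurina algebra $\OO/((f)+J)$ has $\tau$ jumps. They form the \emph{Tjurina spectrum}, or Tjurina subspectrum, of Jung, Kim, M.~Saito and Yoon \cite{JKSY1}. This analytic invariant refines the Tjurina number: it tells which $\mu-\tau$ spectral numbers are lost in the quotient. The lost numbers satisfy a graded symmetry \cite{JKSY2}, and the behaviour of the Tjurina spectrum under Thom--Sebastiani sums is described in \cite{ZZ}.

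Following Zariski \cite{Zar}, one asks for the value of such an invariant on the generic curve of a topological class. For irreducible curves, the generic Tjurina number is given by an algorithm of Peraire \cite{Per} and by the formulas of \cite{ABAM} and \cite{GH}, which rest on Genzmer's computation of the number of moduli \cite{Gen}. The generic $b$-exponents of irreducible curves were predicted by Yano and established by Blanco \cite{Bla}. The generic Tjurina spectrum is accessible for the classes of $x^a+y^b$, where a single weight governs the filtration, through the work of Brian\c{c}on, Granger and Maisonobe \cite{BGM}. To our knowledge it has not been determined in general, even for branches with two Puiseux pairs.

In this paper we solve the problem for all topological classes, with any number of branches. Let $E=\sum E_i$ be the exceptional divisor of the embedded resolution, $\St$ the strict transform, and $N_i$ the order of $f$ along $E_i$. The two spectra agree in $(0,1]$. We prove (Theorem \ref{main}) that for $0<\beta\le 1$ the number of Tjurina spectral numbers in $(1,1+\beta)$ is at least
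\[
\max\ \bigl\{A\cdot(A+G+\St)-|E-G|\bigr\},
\]
and that the generic curve attains this bound for all $\beta$ at once. Here $G$ is a reduced subdivisor of $E$, the symbol $|E-G|$ is the number of components not in $G$, and $A=\sum a_iE_i$ is an integral cycle with $A\ge E-G$ and $a_i<\beta N_i$. The case $\beta=1$ is the minimal Tjurina number.

Our tool is the Saito module $\Omega^1(S)$, whose role in the study of generic curves was brought out in \cite{Gen} and \cite{GH}. We filter it by half-integer orders along the $E_i$, the half recording whether $E_i$ is dicritical, and we compute the Hilbert function of this filtration for a generic curve. The answer has the same shape as the formula of Nagy and N\'emethi \cite{NN} for functions on a generic normal surface singularity.

Section 2 introduces the filtration and computes its Euler characteristic. Section 3 expresses the Tjurina spectrum of any curve through the filtration. Section 4 contains the vanishing theorem and the formula for the generic Tjurina spectrum.

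\section{A filtration of the Saito module.}

The Saito module $\Omega^1(S)$ consists of the germs of holomorphic $1$-forms $\omega$ such that
\[
\omega\wedge\dd f=gf\,\dd x\wedge\dd y\quad\text{for some }g\in\OO.
\]
The function $g$ is the \emph{cofactor} of $\omega$. By K.~Saito \cite{KS}, this module is free of rank two, and a basis satisfies $\omega_1\wedge\omega_2=(\text{unit})\,f\,\dd x\wedge\dd y$.

Let $\pi:X\to(\C^2,0)$ be the minimal embedded resolution of $S$; a node is blown up once. We regard $X$ as a germ along the exceptional divisor $E=E_1+\dots+E_n$, where $E_1$ comes from the first blowing-up. Write
\[
\operatorname{div}(f\circ\pi)=N+\St,\qquad N=\sum N_iE_i .
\]
Thus $N\cdot E_i=-\St\cdot E_i$. We identify cycles with their vectors of coefficients and compare them coefficientwise. Every effective cycle $Y$ has $H^1(\OO_Y)=0$, so a line bundle on $Y$ is determined by its degrees on the components \cite{Art}.

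Three classes will serve as examples, under the same numbers in each section.

\begin{ex*}[\textbf{1}]
For the ordinary point of multiplicity $m\ge3$ we have $E_1^2=-1$ and $N_1=m$.
\end{ex*}

\begin{ex*}[\textbf{2}]
For the class of $(y^3-x^6)(x^3-y^6)$ we have $\mu=37$ and $N=(6,9,9)$. The curve $E_1$ has self-intersection $-3$ and meets the $(-1)$-curves $E_2$ and $E_3$. Each of these meets three branches.
\end{ex*}

\begin{ex*}[\textbf{3}]
For the class of the branch $(t^6,t^9+t^{10})$ we have $\mu=42$ and $N=(6,9,18,19,38,57)$. The self-intersections are $(-3,-2,-4,-2,-2,-1)$. The dual graph has the edges $13$, $23$, $36$, $45$, $56$, and $\St$ meets $E_6$.
\end{ex*}

\begin{defn}
Let $\omega\neq0$ be a meromorphic $1$-form on $X$. Take coordinates $(u,v)$ at a general point of $E_i=\{u=0\}$ and write
\[
\omega=u^a\Bigl(P\,\frac{\dd u}{u}+Q\,\dd v\Bigr),
\]
with $P,Q$ holomorphic and not both divisible by $u$. We put $w_i(\omega)=a$ if $u\nmid P$, and $w_i(\omega)=a+\frac12$ if $u\mid P$.
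\end{defn}

The second case occurs exactly when $E_i$ is dicritical for $\omega$. For $w\in(\frac12\Z)^n$, let $G_w$ be the sum of the $E_i$ with $w_i\in\Z$, and set
\[
\F_w=\Omega^1_X\bigl(\log(G_w+\St)\bigr)\otimes\OO_X\bigl(-\lfloor w\rfloor-\St\bigr).
\]
This sheaf is locally free, so its sections can be recognized in codimension one. They are the meromorphic forms which are holomorphic off $E$, restrict to zero on $\St$, and have order at least $w_i$ along $E_i$. Hence $\F_{w'}\subset\F_w$ when $w'\ge w$, and
\[
H^0(\F_w)=\Omega^1(S)_w:=\{\omega\in\Omega^1(S):\ w_i(\pi^*\omega)\ge w_i\ \text{for all } i\}.
\]
We omit $\pi^*$ from now on. A form pulled back from $(\C^2,0)$ restricts to zero on each $E_i$, so $\Omega^1(S)_E=\Omega^1(S)$. Note also that $w(\dd f)=N$.

We attach to $w$ the topological quantity
\begin{equation}\label{q}
q(w)=A\cdot(A+G+\St)-|E-G|,\qquad A=N-\lfloor w\rfloor,\quad G=G_w .
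\end{equation}
The vector $w$ and the pair $(A,G)$ determine each other, and $w\le N$ if and only if $A\ge E-G$. Clearly $q(N)=0$.

\begin{lem}\label{chi}
If $w\le w'$, then $\chi(\F_w/\F_{w'})=q(w)-q(w')$.
\end{lem}

\begin{proof}
By additivity we may take $w'=w+\frac12E_i$.

If $w_i\in\Z$, the residue along $E_i$ identifies the quotient with $\OO_{E_i}(-\lfloor w\rfloor-\St)$. Its Euler characteristic is $A\cdot E_i+1$. The pair $(A,G)$ becomes $(A,G-E_i)$, so $q$ drops by the same amount.

If $w_i\notin\Z$, restriction to $E_i$ identifies the quotient with $\Omega^1_{E_i}(G-\lfloor w\rfloor)$. Its Euler characteristic is $(A+G+\St)\cdot E_i-1$. The pair becomes $(A-E_i,G+E_i)$, and again $q$ drops by the same amount.
\end{proof}

\begin{lem}\label{nef}
Suppose that $L=\OO_X(-\lfloor w\rfloor-\St)$ has nonnegative degree on each component of $G=G_w$. Then $H^1(\F_w|_Y)=0$ for every effective cycle $Y$ supported on $G$.
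\end{lem}

\begin{proof}
We first show that $H^1(\Omega^1_X(\log G)|_Y)=0$. The space $H^1(\Omega^1_X)$ is spanned by Chern classes of line bundles, since each blowing-up adds the class of its exceptional curve. It surjects onto $H^1(\Omega^1_X(\log G))$, by the residue sequence and the vanishing of $H^1(\OO_{E_i})$. It therefore surjects onto $H^1(\Omega^1_X(\log G)|_Y)$.

The image of the Chern class of a line bundle depends only on its restriction to $2Y$. The intersection form of $G$ is negative definite, so a positive power of the bundle has the same degrees on $G$ as $\OO_X(Z)$, for some cycle $Z$ supported on $G$. The two bundles are then isomorphic on $2Y$. The class of $\OO_X(Z)$ in $H^1(\Omega^1_X(\log G))$ is zero, being the coboundary of the logarithmic derivatives of local equations of $Z$. This proves the first assertion.

By hypothesis, $L|_Y$ is the line bundle of a sum of discs transverse to $G$. It thus has a section with finitely many zeros. Multiplication by this section gives a map $\Omega^1_X(\log G)|_Y\to\F_w|_Y$ whose cokernel has finite support. Such a map is onto on $H^1$.
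\end{proof}

For $E\le w\le N$ we define
\[
\Q_w=\F_w/\F_N,\qquad d_S(w)=\dim_\C\Omega^1(S)_w/\Omega^1(S)_N .
\]

\begin{prop}\label{bound}
We have $H^1(\F_N)=0$. For $E\le w\le N$,
\[
d_S(w)=h^0(\Q_w)=q(w)+h^1(\Q_w)\qquad\text{and}\qquad d_S(w)\ge\max_{w\le w'\le N}q(w').
\]
\end{prop}

\begin{proof}
For $w=N$ we have $G_w=E$ and $L$ is trivial. Lemma \ref{nef} and the theorem on formal functions give $H^1(\F_N)=0$. Hence $d_S(w)=h^0(\Q_w)$, and the second equality follows from Lemma \ref{chi}. Finally, $d_S(w)\ge d_S(w')\ge q(w')$ whenever $w\le w'\le N$.
\end{proof}

\section{The Saito module and the Tjurina spectrum of $S$.}

Let $M=\OO/J$, identified with $\Omega^2/\dd f\wedge\Omega^1$ by means of $\dd x\wedge\dd y$. We index the decreasing $V$-filtration of $M$ so that the spectrum lies in $(0,2)$. The multiplicity of $\gamma$ in the Tjurina spectrum is $\dim\operatorname{Gr}^\gamma_V(M/fM)$. For $0\le\alpha<1$, the multiplier ideal $\J_\alpha$ of $f^\alpha$ consists of the $g\in\OO$ such that $g\,\dd x\wedge\dd y$ vanishes to order at least $\lfloor\alpha N_i\rfloor$ along each $E_i$.

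We use the following results of Varchenko and M.~Saito. For (1) and (2), see \cite{Var1}, \cite{Var2} and \cite{MS}. For (3), see \cite{BS} and the comparison of $V$-filtrations in \cite{JKSY1}.

\begin{thm*}
The $V$-filtration of $M$ has the following properties.
\begin{enumerate}
\item $V^{>0}=M$ and $fV^{\ge\alpha}\subset V^{\ge\alpha+1}$.
\item For the Grothendieck residue pairing, $(V^{>\alpha})^\perp=V^{\ge2-\alpha}$.
\item For $0\le\alpha<1$, the space $V^{>\alpha}$ is the image of $\J_\alpha$.
\end{enumerate}
\end{thm*}

By (1), the Tjurina spectrum agrees with the Steenbrink spectrum in $(0,1]$. This common part has $\delta$ elements, where $\delta$ is the delta invariant of $S$. The rest is encoded by the function
\[
T_S(\beta)=\#\{\text{Tjurina spectral numbers in }(1,1+\beta)\},\qquad 0<\beta\le1,
\]
where we count with multiplicities. In particular $T_S(1)=\tau-\delta$.

\begin{lem}\label{cofactor}
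Let $0\le\alpha<1$ and $0\neq\omega\in\Omega^1(S)$. The cofactor of $\omega$ belongs to $\J_\alpha$ if and only if $\lfloor w_i(\omega)\rfloor>\alpha N_i$ for all $i$.
\end{lem}

\begin{proof}
Put $B=\lfloor w(\omega)\rfloor=\sum b_iE_i$. The form $\dd f/f$ is a nowhere vanishing section of $\Omega^1_X(\log(E+\St))$. The wedge product with it gives an exact sequence of vector bundles
\[
0\to\OO_X(-B-\St)\to\F_B\to\Omega^2_X(E-B)\to0 .
\]
The section $\omega$ of $\F_B$ does not vanish identically on any $E_i$, and its image is $g\,\dd x\wedge\dd y$. This $2$-form therefore has order at least $b_i-1$ along $E_i$. If $b_i>\alpha N_i$ for all $i$, it follows that $g\in\J_\alpha$.

Conversely, let $g\in\J_\alpha$ and suppose that $\lambda=\min_i b_i/N_i$ satisfies $\lambda\le\alpha$. Choose $i$ attaining the minimum. Then $g\,\dd x\wedge\dd y$ has order at least $\lfloor\alpha N_i\rfloor\ge b_i$ along $E_i$, so it restricts to zero in $\Omega^2_X(E-B)|_{E_i}$. Hence $\omega|_{E_i}$ is a nonzero section of $\OO_{E_i}(-B-\St)$, and
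\[
0\ \ge\ (B+\St)\cdot E_i=(B-\lambda N)\cdot E_i+(1-\lambda)\,\St\cdot E_i .
\]
The cycle $B-\lambda N$ is effective and does not contain $E_i$, and $\lambda<1$. So both terms on the right vanish. In other words, $E_i$ does not meet $\St$, and all its neighbours also attain the minimum. As $E$ is connected, no component meets $\St$. This is a contradiction.
\end{proof}

For $0<\beta\le1$, define $w^\beta\in\Z^n$ by $w^\beta_i=\lfloor(1-\beta)N_i\rfloor+1$. Then $E\le w^\beta\le N$.

\begin{thm}\label{spectrum}
For every reduced singular curve $S$ and every $0<\beta\le1$, the number of Tjurina spectral numbers in $[1+\beta,2)$ is $\dim\Omega^1(S)/\Omega^1(S)_{w^\beta}$. Consequently
\[
T_S(\beta)=d_S(w^\beta).
\]
\end{thm}

\begin{proof}
Put $\alpha=1-\beta$, and let $C\subset M$ be the annihilator of $f$. Then $(fM)^\perp=C$. By (2), the number in question is
\begin{align*}
\dim V^{\ge2-\alpha}-\dim\bigl(V^{\ge2-\alpha}\cap fM\bigr)
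&=\dim M/V^{>\alpha}-\dim M/(V^{>\alpha}+C)\\
&=\dim C/(C\cap V^{>\alpha}).
\end{align*}
As in \cite{GH}, we use that the cofactors form the ideal $(J:f)$. So taking the cofactor maps $\Omega^1(S)$ onto $C$.

Moreover $J\subset\J_\alpha$. Indeed, for a holomorphic $1$-form $\eta$ on $(\C^2,0)$, the form $(\dd f/f)\wedge\eta$ has no pole along $E_i$, so $\dd f\wedge\eta$ has order at least $N_i$. By (3), a cofactor thus has its class in $V^{>\alpha}$ exactly when it lies in $\J_\alpha$. Lemma \ref{cofactor} now gives
\[
C/(C\cap V^{>\alpha})\simeq\Omega^1(S)/\Omega^1(S)_{w^\beta},
\]
which is the first assertion. For small $\beta$ we have $w^\beta=N$, so $\dim\Omega^1(S)/\Omega^1(S)_N$ counts all Tjurina spectral numbers greater than $1$. The second assertion follows by subtraction.
\end{proof}

\begin{cor}\label{top}
Let $\{\omega_1,\omega_2\}$ be a basis of $\Omega^1(S)$ and $m$ the multiplicity of $S$. The largest Tjurina spectral number of $S$ is
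\[
2-\min_{i,k}\frac{\lfloor w_i(\omega_k)\rfloor}{N_i}\ \ge\ \frac32-\frac1m .
\]
\end{cor}

\begin{proof}
The minimum is at most $1$, since $w(\dd f)=N$. By Theorem \ref{spectrum}, the interval $[1+\beta,2)$ contains no Tjurina spectral number exactly when both $\omega_k$ lie in $\Omega^1(S)_{w^\beta}$. This gives the formula when the minimum is less than $1$.

Since $\omega_1\wedge\omega_2$ has multiplicity $m$, one of the two forms has multiplicity $\nu\le m/2$. For this form $\lfloor w_1\rfloor=\nu+1$, while $N_1=m$. This gives the inequality, and shows that the minimum is less than $1$ if $m\ge3$. If $m=2$, then $S$ is a singularity $A_k$ and its two spectra coincide. There is no spectral number greater than $1$ only for the node, whose spectrum is $\{1\}$.
\end{proof}

\begin{ex*}[\textbf{1}]
If $f$ is homogeneous, the forms $x\,\dd y-y\,\dd x$ and $\dd f$ are a basis, with orders $\frac52$ and $m$. For $j<m$, Theorem \ref{spectrum} counts $\dim\OO/(x,y)^{j-1}=\binom j2$ numbers in $[2-\frac jm,2)$. This is the count for the Steenbrink spectrum, in agreement with $\mu=\tau$.
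\end{ex*}

\section{The generic Tjurina spectrum.}

Fix a topological class, together with a numbering of its resolution graph. The sequences of blowings-up of this combinatorial type are parametrized by a smooth irreducible variety, since each centre is either determined or free to move in an open subset of an exceptional line. Over this variety, the polynomials of a fixed large degree with the prescribed multiplicities at the centres form a vector bundle. Those which define a curve of the class form a dense open subset $\mathcal L$ of it (see \cite{KP}). By finite determinacy, every analytic type of the class occurs in the irreducible family $\mathcal L$.

\begin{defn}
The curve $S$ is \emph{generic} if, for every $w\in(\frac12\Z)^n$ with $E\le w\le N$, the number $d_S(w)$ is the smallest possible in the class.
\end{defn}

The sheaves $\Q_w$ vary in a flat family with proper support over $\mathcal L$, and $d_S(w)=h^0(\Q_w)$. There are finitely many $w$ to consider. By semicontinuity, the generic curves form a dense Zariski open subset of $\mathcal L$.

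The next result is the main step. Its proof cuts $X$ along an annulus and glues it back differently, as in the classical Schiffer variation of a Riemann surface.

\begin{thm}\label{vanishing}
Let $S$ be generic and let $\omega\in\Omega^1(S)$ satisfy $w(\omega)\le N$. Then $H^1(\Q_{w(\omega)})=0$.
\end{thm}

\begin{proof}
Write $w=w(\omega)$, $G=G_w$ and $\Q=\Q_w$. The sheaf $\Q$ is annihilated by $\OO_X(-N)$, so it lives on the compact curve defined by the cycle $N$. Suppose that $H^1(\Q)\ne0$. By Serre duality there is a homomorphism
\[
\eta:\Q\longrightarrow\Omega^2_X(N)/\Omega^2_X
\]
to the dualizing sheaf of this curve which induces a nonzero map on $H^1$.

\textbf{Step 1.} \emph{Lie derivatives along a dicritical component.} Let $E_i\not\subset G$, so that $w_i=a+\frac12$ with $a\ge1$. At a general point of $E_i=\{u=0\}$, the form $u^{-a}\omega$ defines a regular foliation transverse to $E_i$. Thus $\omega=u^ah\,\dd v$ for a suitable coordinate $v$ and a unit $h$. Replacing $u$ by $uh^{1/a}$, we obtain
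\[
\omega=u^a\,\dd v,\qquad\F_w=u^a\,\Omega^1_X
\]
near this point. Cover $E$ by a small disc $U=\{|v|<2\rho\}\subset E_i$ and by $U'=E\setminus\{|v|\le\rho\}$.

Let $\sigma=u^a(P\,\dd u+Q\,\dd v)$, where $P$ and $Q$ are holomorphic near $U$ except for a pole along $v=0$. Put
\[
R=\int_0^uP\,\dd u,\qquad\xi=\frac1a\Bigl(Q-\frac{\partial R}{\partial v}\Bigr)u\frac{\partial}{\partial u}+R\frac{\partial}{\partial v}.
\]
The vector field $\xi$ is holomorphic near the annulus $U\cap U'$ and vanishes on it. Its Lie derivative satisfies
\[
\operatorname{Lie}_\xi\omega=u^a\Bigl(Q-\frac{\partial R}{\partial v}\Bigr)\dd v+u^a\,\dd R=\sigma .
\]

\textbf{Step 2.} \emph{The \v{C}ech class of $\sigma$ in $H^1(\Q)$ is zero.} Glue neighbourhoods of $U$ and $U'$ by $\exp(t\xi)$, for $t$ small. We get a family of surfaces $X_t$ containing $E$ and $\St$, with $X_0=X$. The self-intersections of the components of $E$ do not depend on $t$. So $E$ contracts to a smooth point, and $X_t$ is the resolution of a curve $S_t$ of the same topological class.

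The sheaves $\Q_w$ of the curves $S_t$ form a flat family with proper support. The function $t\mapsto d_{S_t}(w)$ is upper semicontinuous, and it is minimal at $t=0$ because $S$ is generic. It is therefore constant near $0$. By Grauert's theorem, the image of $\omega$ in $H^0(\Q)$ extends to a section of the family. This extension consists of sections $\omega_t$ of $\Q$ on $U$ and $\omega'_t$ of $\Q$ on $U'$, with $\omega_t=\exp(t\xi)^*\omega'_t$ on the annulus. Differentiating at $t=0$ gives
\[
\dot\omega_0-\dot\omega'_0=\operatorname{Lie}_\xi\omega=\sigma\quad\text{in }\Q(U\cap U').
\]
Hence $\sigma$ is a coboundary.

\textbf{Step 3.} \emph{The image of $\eta$ is supported on $G$.} The dualizing sheaf has no nonzero section with finite support. So, if the assertion fails, $\eta$ is nonzero at a general point of some $E_i\not\subset G$. There is then a local section $\sigma_0$ of $\F_w$ such that $\eta(\sigma_0)$ has a nonzero coefficient on some $u^{-j-1}v^l\,\dd u\wedge\dd v$, with $j,l\ge0$. Take $\sigma=u^jv^{-l-1}\sigma_0$. The trace of the \v{C}ech class of $\eta(\sigma)$ is its residue, which is this nonzero coefficient. This contradicts Step 2.

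\textbf{Step 4.} \emph{Conclusion.} Let $\mathcal R$ be the image of $\eta$. Since $\eta$ is nonzero on $H^1$, we have $H^1(\mathcal R)\ne0$. By Step 3, $\mathcal R$ is a quotient of $\F_w|_Y$ for an effective cycle $Y$ supported on $G$. Hence $H^1(\F_w|_Y)\neq0$.

On the other hand, for each $E_i\subset G$ the residue of $\omega$ along $E_i$ is a nonzero section of $\OO_{E_i}(-\lfloor w\rfloor-\St)$. So Lemma \ref{nef} applies and gives $H^1(\F_w|_Y)=0$. This contradiction proves the theorem.
\end{proof}

\begin{cor}\label{hilbert}
If $S$ is generic and $E\le w\le N$, then
\[
d_S(w)=\max_{w\le w'\le N}q(w').
\]
\end{cor}

\begin{proof}
A general element $\omega$ of $\Omega^1(S)_w$ minimizes all the orders $w_i$ simultaneously. Put $w'=w(\omega)$. Then $\Omega^1(S)_{w'}=\Omega^1(S)_w$, and $w\le w'\le N$ because $\dd f\in\Omega^1(S)_w$. Theorem \ref{vanishing} and Proposition \ref{bound} give $d_S(w)=d_S(w')=q(w')$. The opposite inequality is in Proposition \ref{bound}.
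\end{proof}

We can now prove the formula announced in the introduction.

\begin{thm}\label{main}
For $0<\beta\le1$, let
\[
T(\beta)=\max\ \bigl\{A\cdot(A+G+\St)-|E-G|\bigr\}.
\]
The maximum is taken over the finite set of pairs of integral cycles $G$ and $A=\sum a_iE_i$ such that
\[
0\le G\le E,\qquad A\ge E-G,\qquad a_i<\beta N_i\ \text{ for all } i .
\]
Every curve $S$ of the topological class satisfies $T_S(\beta)\ge T(\beta)$, and a generic curve satisfies $T_S(\beta)=T(\beta)$ for all $\beta$.

Thus the generic Tjurina spectrum consists of the spectral numbers in $(0,1]$ and of the numbers $1+\beta$ for which $T$ jumps at $\beta$. The multiplicity of $1+\beta$ is the size of the jump.
\end{thm}

\begin{proof}
Let $w'$ correspond to $(A,G)$ as in (\ref{q}). We have seen that $w'\le N$ means $A\ge E-G$. The condition $w'\ge w^\beta$ means $N_i-a_i>(1-\beta)N_i$, that is, $a_i<\beta N_i$. Hence $T(\beta)$ is the maximum of $q(w')$ over $w^\beta\le w'\le N$. It remains to combine Theorem \ref{spectrum} with Proposition \ref{bound} and Corollary \ref{hilbert}.
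\end{proof}

The lower bound of Corollary \ref{top} has a counterpart for generic curves. Let $K=\sum k_iE_i$ be the divisor of $\dd x\wedge\dd y$ on $X$.

\begin{cor}
The Tjurina spectral numbers of a generic curve are at most
\[
\frac32+\max_i\frac{k_i}{2N_i}.
\]
\end{cor}

\begin{proof}
We first check that $q(w)\le\tau-\delta$ for every $w\in(\frac12\Z)^n$. Choose $w'$ with $w'\ge w$ and $w'\ge N$. Lemma \ref{chi} and the vanishing of $H^1(\F_N)$ give
\[
\dim H^0(\F_w)/H^0(\F_{w'})-\dim H^0(\F_N)/H^0(\F_{w'})=q(w)+h^1(\F_w).
\]
Since $H^0(\F_w)\subset\Omega^1(S)$, the left side is at most $d_S(E)=\tau-\delta$.

Now let $\omega$ be a general element of $\Omega^1(S)$, and let $(A,G)$ correspond to $w(\omega)$. By Theorem \ref{vanishing}, $q(w(\omega))=\tau-\delta$, so this pair maximizes $q$ without any constraint. Let $E_p^*$ be the total transforms of the exceptional curves of the successive blowings-up. They are effective, they satisfy $E_p^*\cdot E_{p'}^*=-\delta_{pp'}$, and their sum is $K$. Write
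\[
2A+G-N=\sum c_pE_p^* .
\]
Replacing $A$ by $A-E_p^*$ changes $q$ by $c_p-1$, so $c_p\le1$. Therefore $2A\le N+K$. By Corollary \ref{top}, the largest Tjurina spectral number is $1+\max_ia_i/N_i$, and the bound follows.
\end{proof}

To compute $T$, write $G=\sum g_iE_i$ and $t_i=2a_i+g_i$. The expression to be maximized becomes
\[
\sum_i\Bigl(E_i^2\Bigl\lfloor\frac{t_i^2}4\Bigr\rfloor+(\St\cdot E_i)\Bigl\lfloor\frac{t_i}2\Bigr\rfloor+g_i-1\Bigr)+\sum_{\text{edges }ij}\Bigl\lfloor\frac{t_it_j}2\Bigr\rfloor .
\]
Since the graph is a tree, the variables can be eliminated one at a time, starting from its ends.

\begin{ex*}[\textbf{1}]
For $A=aE_1$ the two possible values are $a(m-1-a)$ and $a(m-a)-1$. So $1+\frac jm$ occurs in the generic Tjurina spectrum $m-2$ times for $j=1$, and $m+1-2j$ times for $2\le j\le m/2$. It does not occur for $j>m/2$.
\end{ex*}

\begin{ex*}[\textbf{2}]
Here $\delta=21$. The function $T$ jumps at $\frac19,\frac29,\frac13,\frac49$ and takes the successive values $4,8,10,12$. These are attained with $G=E$ and
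\[
A=(0,1,1),\quad(1,2,2),\quad(2,3,3),\quad(2,4,4).
\]
The multiplicities of the numbers greater than $1$ are as follows.
\[
\begin{array}{l|cccccc}
 & 10/9 & 11/9 & 4/3 & 13/9 & 14/9 & 5/3\\ \hline
\text{Steenbrink spectrum} & 4&4&3&2&2&1\\
\text{generic Tjurina spectrum} & 4&4&2&2&0&0
\end{array}
\]
\end{ex*}

\begin{ex*}[\textbf{3}]
Again $\delta=21$. Put $\phi_k(t)=\sum_{j\ge1}\max(t-kj,0)$. After $t_1,t_2,t_4,t_5$ are eliminated, the expression is
\[
t_3+t_6-2-4\Bigl\lfloor\frac{t_3^2}4\Bigr\rfloor-\Bigl\lfloor\frac{t_6^2}4\Bigr\rfloor+\Bigl\lfloor\frac{t_3t_6}2\Bigr\rfloor+\phi_6(t_3)+\phi_4(t_3)+\phi_3(t_6),
\]
subject to $\lfloor t_3/2\rfloor<18\beta$ and $\lfloor t_6/2\rfloor<57\beta$. Its maximum jumps by one at $\beta=\frac1{18}$ and at $\beta=\frac j{57}$ for
\[
j=1,\,2,\,4,\,5,\,7,\,8,\,10,\,11,\,13,\,14,\,17,\,20,\,23 .
\]
So the generic Tjurina number is $21+14=35$, the value given by the formula of \cite{GH}. The seven spectral numbers lost by a generic curve are
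\[
\frac{73}{57},\quad\frac{25}{18},\quad\frac{83}{57},\quad\frac{86}{57},\quad\frac{89}{57},\quad\frac{92}{57},\quad\frac{31}{18}.
\]
They are not the seven largest, since $\frac{74}{57}$, $\frac{77}{57}$ and $\frac{80}{57}$ remain in the Tjurina spectrum.
\end{ex*}

\begin{thebibliography}{99}

\bibitem{ABAM} M. Alberich-Carrami\~nana, P. Almir\'on, G. Blanco and A. Melle-Hern\'andez, \emph{The minimal Tjurina number of irreducible germs of plane curve singularities}, Indiana Univ. Math. J. 70 (2021).

\bibitem{Art} M. Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962).

\bibitem{Bla} G. Blanco, \emph{Yano's conjecture}, Invent. Math. 226 (2021).

\bibitem{BGM} J. Brian\c{c}on, M. Granger and Ph. Maisonobe, \emph{Le nombre de modules du germe de courbe plane $x^a+y^b=0$}, Math. Ann. 279 (1988).

\bibitem{BS} N. Budur and M. Saito, \emph{Multiplier ideals, $V$-filtration, and spectrum}, J. Algebraic Geom. 14 (2005).

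\bibitem{Gen} Y. Genzmer, \emph{Dimension of the moduli space of a germ of curve in $\C^2$}, Int. Math. Res. Not. (2022).

\bibitem{GH} Y. Genzmer and M. E. Hernandes, \emph{On the Saito basis and the Tjurina number for plane branches}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{JKSY1} S.-J. Jung, I.-K. Kim, M. Saito and Y. Yoon, \emph{Hodge ideals and spectrum of isolated hypersurface singularities}, Ann. Inst. Fourier 72 (2022).

\bibitem{JKSY2} S.-J. Jung, I.-K. Kim, M. Saito and Y. Yoon, \emph{Tjurina spectrum and graded symmetry of missing spectral numbers}, preprint (2024).

\bibitem{KP} S. Kleiman and R. Piene, \emph{Enriques diagrams, arbitrarily near points, and Hilbert schemes}, Rend. Lincei Mat. Appl. 22 (2011).

\bibitem{NN} J. Nagy and A. N\'emethi, \emph{The Abel map for surface singularities II. Generic analytic structure}, Adv. Math. 371 (2020).

\bibitem{Per} R. Peraire, \emph{Tjurina number of a generic irreducible curve singularity}, J. Algebra 196 (1997).

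\bibitem{KS} K. Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980).

\bibitem{MS} M. Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst. Fourier 39 (1989).

\bibitem{Var1} A. N. Varchenko, \emph{Asymptotic Hodge structure in the vanishing cohomology}, Math. USSR Izv. 18 (1982).

\bibitem{Var2} A. N. Varchenko, \emph{On the local residue and the intersection form on the vanishing cohomology}, Math. USSR Izv. 26 (1986).

\bibitem{Zar} O. Zariski, \emph{The moduli problem for plane branches}, with an appendix by B. Teissier, University Lecture Series 39, Amer. Math. Soc., 2006.

\bibitem{ZZ} S. Zheng and H. Zuo, \emph{Hodge--Tjurina numbers, Tjurina spectra, and Thom--Sebastiani formulas}, arXiv:2610.08290.

\end{thebibliography}

\end{document}
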